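\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pl}{\mathrm{pl}}

\title{Ill-posedness above $H^3$ for elastic waves\\ driven by birefringence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An, Chen and Yin proved that the Cauchy problem for three-dimensional elastic waves is ill-posed in $H^3(\R^3)$, which is the threshold for a single wave equation. We show that the threshold for elastic waves is strictly higher. For generic material constants and every $s<\frac{25}8$, we construct smooth data, arbitrarily small in $H^s$, whose solutions form shocks in arbitrarily short time. On a hyperplane of material constants, we obtain norm inflation for $s$ up to $\frac{13}4$. In the opposite direction, we prove for all material constants that the problem is well-posed for small data in $H^s$ when $s>\frac{10}3$, improving the classical range $s>\frac72$. The counterexamples come from a small prestrain, which splits the two shear speeds and creates flat directions on the slowness surface.
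\end{abstract}

\section{Introduction}
This paper concerns the least Sobolev regularity at which the equations of nonlinear elasticity can be solved in three space dimensions. The displacement $U$ of a homogeneous isotropic hyperelastic body obeys
\begin{equation}\label{wave}
\partial_t^2U-c_2^2\Delta U-(c_1^2-c_2^2)\nabla(\nabla\cdot U)=\mathcal N(\nabla U,\nabla^2U),\qquad c_1>c_2>0 .
\end{equation}

For small smooth data, John \cite{John} showed that singularities can form, while Sideris \cite{Sideris} and Agemi \cite{Agemi} obtained global solutions under a null condition. For rough data, Hughes, Kato and Marsden \cite{HKM} proved local well-posedness in $H^s$ for $s>\frac72$. To our knowledge this is still the best result for general materials.

For a single wave equation of the same form the threshold is $H^3$, by the counterexamples of Lindblad \cite{Lindblad} and the theorem of Smith and Tataru \cite{ST}. An, Chen and Yin \cite{ACY} carried the $H^3$ counterexample over to \eqref{wave}, using a shock in the fastest wave. An, Chen and Yu \cite{ACYu} then proved, for a special class of harmonic materials, a positive result with the divergence part in $H^{3+}$ and the curl part in $H^{4+}$. These results suggest that $H^3$ is also the threshold for elastic waves.

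Our main conclusion is that it is not: \emph{for generic materials the threshold lies between $\frac{25}8$ and $\frac{10}3$.} The additional loss is caused by the slow shear wave.

\subsection{Statements of equations and main theorems}
We consider the same system as \cite{ACY}, with the same constants. Let $G=\nabla U$, and let $k_1,k_2,k_3$ be the principal invariants of $G+G^T+GG^T$. Let $W_2(G)$ and $W_3(G)$ be the quadratic and cubic parts of the stored energy
\[
\tfrac12\gamma_{11}k_1^2+\gamma_2k_2+\tfrac16\gamma_{111}k_1^3+\gamma_{12}k_1k_2+\gamma_3k_3+\cdots .
\]
With $W=W_2+W_3$, the elastic wave system with quadratic nonlinearity is
\begin{equation}\label{main}
\partial_t^2U=\dv DW(\nabla U),\qquad (U,\partial_tU)|_{t=0}=(U_0,U_1).
\end{equation}
It has the form \eqref{wave} with $c_1^2=4\gamma_{11}$ and $c_2^2=-2\gamma_2$. We put
\[
\sigma_0=2(2\gamma_{111}+3\gamma_{11}),\qquad \sigma_1=2(\gamma_{11}-\gamma_{12}),\qquad \sigma_2=2(\gamma_2-\gamma_3).
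\]
The constant $\sigma_2$ measures birefringence, that is, the splitting of the two shear speeds under a small strain. We write $\partial=(\partial_t,\nabla)$ and $\mathcal H^s=H^s(\R^3)\times H^{s-1}(\R^3)$.

Assuming $\sigma_0\sigma_1\ne0$, Theorem 1.1 of \cite{ACY} gives smooth data that tend to zero in $\dot H^3\times\dot H^2$ and whose lifespans tend to zero. Our first theorem raises the exponent.

\begin{thm}\label{shock}
Assume $\sigma_2\neq0$ and $(\sigma_0,\sigma_1)\ne(0,0)$, and let $s<\frac{25}8$. For every $\eta>0$ there are compactly supported smooth data with $\|(U_0,U_1)\|_{\mathcal H^s}\le\eta$ for which the lifespan $T^*$ of the smooth solution of \eqref{main} is at most $\eta$.

Moreover, a shock forms. There are times $(1-\eta)T\le t_0<T^*\le T\le\eta$ and a truncated cone $\bigcup_{t_0\le t\le T}\{t\}\times\Omega_t$, determined by its base, in which the solution continues as a plane simple wave. This wave is smooth for $t<T$, and
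\[
\|U(t)\|_{H^2(\Omega_t)}\to\infty\qquad\text{as }t\to T.
\]
\end{thm}

For some materials the ill-posedness goes further.

\begin{thm}\label{inflation}
Assume $\sigma_2\ne0$ and $4\sigma_1=c_1^2-c_2^2$, and let $\frac{25}8<s<\frac{13}4$. For every $\eta>0$ there are compactly supported smooth data with $\|(U_0,U_1)\|_{\mathcal H^s}\le\eta$, and a time $T\le\eta$, such that the solution of \eqref{main} is smooth on $[0,T]$ and $\|U(T)\|_{H^s}\ge1/\eta$.
\end{thm}

Neither phenomenon can occur above $H^{10/3}$.

\begin{thm}\label{lwp}
Let $s>\frac{10}3$, and let $W$ be any smooth function equal to $W_2+O(|G|^3)$ near $G=0$. For all sufficiently small data in $\mathcal H^s$, problem \eqref{main} has a unique solution with $(U,\partial_tU)\in C([0,1];\mathcal H^s)$ and $\partial\nabla U\in L^2([0,1];L^\infty)$. It satisfies
\begin{equation}\label{apriori}
\|(U,\partial_tU)\|_{L^\infty\mathcal H^s}+\|\partial\nabla U\|_{L^2L^\infty}\lesssim\|(U_0,U_1)\|_{\mathcal H^s},
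\end{equation}
depends continuously on the data, and is smooth if the data belong to every $\mathcal H^k$.
\end{thm}

\noindent{\bf Remark:} Let $s_*$ be the least number such that the conclusion of Theorem \ref{lwp} holds for all $s>s_*$. Then $\frac{25}8\le s_*\le\frac{10}3$ for the materials of Theorem \ref{shock}, and $\frac{13}4\le s_*\le\frac{10}3$ for those of Theorem \ref{inflation}. We do not determine $s_*$ exactly. We also obtain no new ill-posedness when $\sigma_2=0$. In Theorem \ref{shock} we do not exclude further singularities outside the cone during the short interval $(t_0,T)$.

\subsection{Difficulties and Strategies}
\begin{enumerate}[i)]
\item {\it Getting past $H^3$.} A wave of wavelength $\eps$ with $|\nabla^2U|\sim1$ on a set of volume $\mathsf v$ has $H^s$ norm about $\eps^{2-s}\mathsf v^{1/2}$. On a curved slowness surface, the smallest box that does not disperse has sides $\eps,\eps^{1/2},\eps^{1/2}$, and this gives $s=3$. We first apply a small constant strain, which costs little in every $H^s$. The slow shear sheet then has a point with one direction flat to fourth order. There the box has sides $\eps,\eps^{3/4},\eps^{1/2}$, and this gives $s=\frac{25}8$.

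\item {\it A shock in a slow wave.} The box is too narrow to stay inside the domain of dependence of a plane wave for a fixed time, so the one-dimensional method of \cite{ACY} does not apply. We construct an approximate solution backwards from the shock, in coordinates in which it stays smooth. It is exactly planar near the singular point, and we correct it by solving \eqref{main} backwards.

\item {\it Conical refraction.} When $4\sigma_1=c_1^2-c_2^2$, a plane touches the slowness surface along a whole circle. The waves on this circle share one group velocity, so they can stay focused at one moving point. We use the focus to raise the frequency of a second, much shorter wave.

\item {\it Crossing of the shear speeds.} For Theorem \ref{lwp} we need a Strichartz estimate that is uniform over all the ways in which the two shear speeds can meet. We neither diagonalize the system nor build a parametrix. We follow the energy flux in phase space, and count tubes by the area formula.
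\end{enumerate}

\subsection{Main steps in the proof}
\textbf{Step 1: Two prestrained states.} Section \ref{red} computes the acoustic tensor, finds the flat point and the circle, and records a stability lemma.

\textbf{Step 2: Shock formation.} Section \ref{dec} reduces \eqref{main} to a perturbed Burgers equation. Section \ref{con} solves it to any order, and Section \ref{sho} proves Theorem \ref{shock}.

\textbf{Step 3: Well-posedness.} Section \ref{str} proves the Strichartz estimate and Theorem \ref{lwp}.

\textbf{Step 4: Norm inflation.} Section \ref{ill} proves Theorem \ref{inflation}, using the constant coefficient case of Step 3.

\subsection{Other related works}
The effect of conical points and vanishing curvature on linear decay was studied by Liess \cite{Liess1,Liess2}. The circle of tangency is Hamilton's circle from crystal optics; see Boulanger and Hayes \cite{BH} for the analogy with prestrained elastic media. Schippa and Schnaubelt \cite{SS} gained $\frac19$ of a derivative over the energy method for certain Maxwell systems with uniformly nondegenerate conical points. This is the closest earlier result to Theorem \ref{lwp}, which gains $\frac16$. The use of short time intervals is due to Bahouri and Chemin \cite{BC} and Tataru \cite{Tataru}. The length $\lambda^{-1/3}$ used here is Tataru's, as is the use of phase space transforms.

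Shock formation in several dimensions goes back to Alinhac \cite{Alinhac} and Christodoulou \cite{Chr}. Speck \cite{Speck} treated the fastest wave in certain systems with two speeds. Our construction combines Alinhac's change of variables, diffractive geometric optics \cite{JMR}, and backward integration as in Merle \cite{Merle}. Inflating a norm by first producing a large deformation is a strategy of Bourgain and Li \cite{BL}.

\section{Reduction of Equations}\label{red}
Put $d=c_1^2-c_2^2$ and $E=\frac12(G+G^T)$. Expanding the invariants gives
\begin{align*}
W_2&=2\gamma_{11}(\tr G)^2+2\gamma_2\big((\tr G)^2-|E|^2\big),\\
W_3&=2(\gamma_{11}+\gamma_2)|G|^2\tr G-2\gamma_2\tr(G^2G^T)+(\tfrac43\gamma_{111}+4\gamma_{12})(\tr G)^3\\
&\qquad-4\gamma_{12}|E|^2\tr G+8\gamma_3\det E .
\end{align*}
In particular,
\begin{equation}\label{rankone}
W_3(r\otimes e_1)=\tfrac13\sigma_0r_1^3+\sigma_1r_1(r_2^2+r_3^2).
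\end{equation}
The acoustic tensor is the symmetric matrix $Q(G,\xi)$ defined by
\[
r\cdot Q(G,\xi)r=D^2W(G)[r\otimes\xi,r\otimes\xi].
\]
We write $\omega(G,\xi)^2$ for its lowest eigenvalue, and omit $G$ when it is a fixed state $G_0$.

\begin{prop}\label{acoustic}
If $\tr G=0$ and $m=r\times\xi$, then
\begin{equation}\label{Q}
r\cdot Q(G,\xi)r=m\cdot Sm+(r\cdot\xi)(r\cdot N\xi),
\end{equation}
where $S=c_2^2I+2\sigma_2E$ and $N=c_1^2I+2(4\sigma_1-d)E+2d(G-E)$.
\end{prop}
\begin{proof}
The part $W_2$ contributes $c_2^2|m|^2+c_1^2(r\cdot\xi)^2$. Since $W_3$ is a cubic form, it contributes $2DW_3(r\otimes\xi)[G]$. The derivatives at $r\otimes\xi$, in the direction $G$, of the five invariants in $W_3$ are, in order,
\begin{gather*}
2(r\cdot\xi)\,r\cdot G\xi,\qquad |\xi|^2r\cdot Er+|r|^2\xi\cdot E\xi+(r\cdot\xi)\,r\cdot G\xi,\qquad 0,\\
2(r\cdot\xi)\,r\cdot E\xi,\qquad -\tfrac14m\cdot Em .
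\end{gather*}
For traceless $E$ we have $|\xi|^2r\cdot Er+|r|^2\xi\cdot E\xi=2(r\cdot\xi)\,r\cdot E\xi-m\cdot Em$. Adding the terms gives \eqref{Q}.
\end{proof}

Both states constructed below commute with the reflection $x_2\mapsto-x_2$, which we call the mirror symmetry.

\begin{lem}[A flat point]\label{flat}
Assume $\sigma_2\ne0$ and $(\sigma_0,\sigma_1)\ne(0,0)$. There are arbitrarily small $G_0$ such that $\omega(e_1)^2$ is a simple eigenvalue, its unit eigenvector $r$ satisfies $W_3(r\otimes e_1)\ne0$, and the following holds. With $v=\nabla\omega(e_1)$ and $H(\xi)=\omega(\xi)-v\cdot\xi$, every monomial in the Taylor series of $H(e_1+k)$ is divisible by $k_3^2$, by $k_2^2k_3$ or by $k_2^4$.
\end{lem}
\begin{proof}
Let $\kappa>0$ be small and $|\varsigma|\le\kappa$. Since $\sigma_2\neq0$, we can choose the traceless matrix $E$ so that
\[
S=c_2^2I+\begin{pmatrix}-\varsigma&0&\kappa\\0&0&0\\ \kappa&0&\varsigma\end{pmatrix}.
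\]
Choose $G_0-E$ proportional to $e_3\otimes e_1-e_1\otimes e_3$ so that $N_{31}=\kappa$. Then $G_0=O(\kappa)$, and
\[
r\cdot Q(e_1)r=(c_2^2+\varsigma)r_2^2+N_{11}r_1^2+\kappa r_1r_3+c_2^2r_3^2 .
\]
The $(r_1,r_3)$ block has lower eigenvalue $\Omega=c_2^2+O(\kappa^2)$. Its unit eigenvector $r$ has $r_1=-\kappa/(2d)+O(\kappa^2)$ and $r_3=1+O(\kappa^2)$. By \eqref{rankone}, $W_3(r\otimes e_1)\ne0$.

The gap $\mathfrak g=c_2^2+\varsigma-\Omega$ changes sign on $[-\kappa,\kappa]$. Let $\varsigma_0$ be its largest zero. For $\varsigma>\varsigma_0$, the eigenvalue $\omega(e_1)^2=\Omega$ is simple. Let $Q'=\partial_{\xi_2}Q(e_1)$. By symmetry $Q'r$ is parallel to $e_2$, and \eqref{Q} gives
\[
2e_2\cdot Q'r=(2S_{13}+N_{31})r_3+(N_{11}+N_{22}-2S_{33})r_1=2\kappa+O(\kappa^2).
\]
Second order perturbation theory yields
\[
\tfrac12\partial_{\xi_2}^2(\omega^2)(e_1)=r\cdot Q(e_2)r-\frac{(e_2\cdot Q'r)^2}{\mathfrak g}=c_2^2+O(\kappa)-\frac{\kappa^2+O(\kappa^3)}{\mathfrak g}.
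\]
This is positive at $\varsigma=\kappa$ and tends to $-\infty$ as $\varsigma\downarrow\varsigma_0$. Fix $\varsigma$ at which it vanishes. The function $H$ is homogeneous of degree one and even in $\xi_2$, and $H$, $\nabla H$ and $\partial_{\xi_2}^2H$ all vanish at $e_1$. The claim on the monomials follows.
\end{proof}

\begin{lem}[A circle of tangency]\label{circle}
Assume $\sigma_2\ne0$ and $4\sigma_1=d$. For small $\kappa>0$ there are a state $G_0=O(\kappa^{\phantom1})$ and a number $v>0$ with the following properties.
\begin{enumerate}[(a)]
\item $\omega(\xi)\ge v|\xi_1|$, with equality on the cone $\xi_2^2+\xi_3^2=\kappa\xi_1\xi_3$. At points of the cone with $\xi_3\ne0$, the eigenvalue is simple, with eigenvector $(0,\xi_3,-\xi_2)$.
\item The eigenvectors for $\omega(\xi)^2$ are orthogonal to $\xi$.
\item $\omega(e_1)^2$ is simple, and $\omega(1,0,\theta)=v\sqrt{1+\theta^2}$ for small $\theta$.
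\item $D_G\omega(G_0,e_1)[G']=\sigma_2G'_{22}/v$ whenever $\tr G'=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Define $v$ by $v^2(3+\kappa^2)=3c_2^2$. Take $G_0$ symmetric and traceless with
\[
m\cdot Sm=v^2\big[(m_1+\kappa m_3)^2+m_2^2+m_3^2\big].
\]
Then $N=c_1^2I$. So $\xi$ is an eigenvector with eigenvalue $c_1^2|\xi|^2$, which gives (b). Since $m_2^2+m_3^2=|\xi_1r-r_1\xi|^2$,
\[
r\cdot Q(\xi)r-v^2\xi_1^2|r|^2=v^2(m_1+\kappa m_3)^2+\big[v^2|\xi|^2r_1^2-2v^2\xi_1r_1(r\cdot\xi)+c_1^2(r\cdot\xi)^2\big].
\]
As $v<c_1$, the bracket is positive definite in $(r_1,r\cdot\xi)$. The right side therefore vanishes exactly when $r_1=r\cdot\xi=m_1+\kappa m_3=0$, and (a) follows.

Next, $Q(e_1)=\operatorname{diag}(c_1^2,v^2(1+\kappa^2),v^2)$. For $\xi=(1,0,\theta)$ and $r=(-\theta,0,1)$ the vector $m$ is parallel to $e_2$, which gives (c). Differentiating \eqref{Q} in $G$ at $r=e_3$, $\xi=e_1$ gives (d).
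\end{proof}

We use the following classical facts (see \cite{HKM,IT}). They hold while $|\nabla U|\le\kappa_0$, where $\kappa_0$ is a small constant. Signals travel with bounded speed, and smooth solutions are unique in the corresponding cones. A smooth solution continues as long as $\partial\nabla U\in L^1L^\infty$. For a solution $U=G_0x+V$ and $k\ge0$,
\begin{equation}\label{tame}
\|\partial V(t)\|_{H^k}\le C_k\exp\big(C_k\|\partial\nabla V\|_{L^1L^\infty}\big)\|\partial V(t_0)\|_{H^k}.
\end{equation}
If $G_0x+\tilde V$ solves the equation up to an error $F$, then
\begin{equation}\label{diff}
\|\partial(V-\tilde V)(t)\|_{L^2}\le Ce^{C\|\partial\nabla(V,\tilde V)\|_{L^1L^\infty}}\big(\|\partial(V-\tilde V)(t_0)\|_{L^2}+\|F\|_{L^1L^2}\big).
\end{equation}

\begin{lem}[Stability]\label{stab}
Let $\frac52<\sigma<k$. Let $\tilde V$ be smooth and compactly supported in $x$ on a time interval of length at most one, with $|G_0|+|\nabla\tilde V|\le\kappa_0/2$ and error $F$. There is $C=C(k,\sigma)$ with the following property. If
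\[
\rho:=Ce^{C\|\partial\nabla\tilde V\|_{L^1L^\infty}}\|F\|_{L^1L^2}^{1-\sigma/k}\|\partial\tilde V\|_{L^\infty H^k}^{\sigma/k}
\]
is sufficiently small, then the solution $G_0x+V$ with the same data as $G_0x+\tilde V$ at a time $t_0$ is smooth on the whole interval, and $\|\partial(V-\tilde V)\|_{L^\infty H^\sigma}\le\rho$.
\end{lem}
\begin{proof}
As long as this bound holds with $2\rho$, Sobolev embedding gives $|G_0+\nabla V|\le\kappa_0$ and $|\partial\nabla(V-\tilde V)|\le1$. Interpolating between \eqref{tame} and \eqref{diff} then gives the bound with $\rho$. Conclude by continuity.
\end{proof}

It suffices to construct perturbations of $G_0x$. Indeed, let $\bar U$ be the solution whose data are $(G_0x,0)$ multiplied by a fixed cutoff equal to one on the unit ball. For small $G_0$ it exists on $[0,1]$, has $H^s$ norm $O(|G_0|)$, and equals $G_0x$ for $|x|\le\frac12$ and small $t$. Hence, for small $T$:
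\begin{equation}\label{glue}
\parbox{0.82\textwidth}{if $G_0x+V$ is a solution on $[0,T]$ and $V$ is supported in $|x|\le\frac14$, then $\bar U+V$ is a solution with compactly supported data.}
\end{equation}

Given a velocity $v\in\R^3$, we work in the moving coordinate $x-vt$, which we again call $x$. With $B=DW_3$, the equation for $V$ becomes
\begin{equation}\label{V}
\mathcal PV:=(\partial_t-v\cdot\nabla)^2V-Q(\nabla)V=\dv B(\nabla V).
\end{equation}
We let $c_*$ bound the speed of propagation in this frame.

\section{Decomposition of Waves}\label{dec}
In Sections \ref{dec}--\ref{sho}, $G_0,r,v,H$ are as in Lemma \ref{flat}. We fix small $T,\delta>0$ and let $\eps\to0$. Constants may depend on $G_0,T,\delta$, but not on $\eps$. Set
\[
\ell_1=\eps^{1-2\delta},\qquad \ell_2=\eps^{3/4-2\delta},\qquad \ell_3=\eps^{1/2-2\delta},\qquad X_j=x_j/\ell_j .
\]
A profile is a function $F(t,X,\theta)$ that is $2\pi$-periodic in $\theta$. We write $\langle F\rangle$ for its mean in $\theta$, and $F^\circ=F-\langle F\rangle$. On profiles of mean zero, $\partial_\theta^{-1}$ is the antiderivative of mean zero. We look for
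\begin{equation}\label{ansatz}
V=\eps^2(\partial_\theta^{-1}a)(t,X,x_1/\eps)+\bar V(t,x),\qquad\langle a\rangle=0 .
\end{equation}

Put $Z_0=\ell_1\partial_t$ and $Z_j=\partial_{X_j}$. Define the commuting operators
\[
(\mathcal K_0,\mathcal K_1,\mathcal K_2,\mathcal K_3)=\eps^{2\delta}\partial_\theta^{-1}\big(Z_0,\ Z_1,\ \eps^{1/4}Z_2,\ \eps^{1/2}Z_3\big).
\]
On profiles of mean zero evaluated at $\theta=x_1/\eps$, the derivatives $\partial_t$ and $\partial_{x_j}$ act as $\eps^{-1}\partial_\theta\mathcal K_0$ and $\eps^{-1}\partial_\theta(\delta_{1j}+\mathcal K_j)$. So $\nabla V=\eps Y$, where $Y_{ij}=(\delta_{1j}+\mathcal K_j)a_i+\eps^{-1}\partial_j\bar V_i$. Equation \eqref{V} follows from
\begin{align}
\mathcal L(\mathcal K)a&=\eps\sum_{j=1}^3(\delta_{1j}+\mathcal K_j)B(Y)^\circ e_j,\label{osc}\\
\mathcal P\bar V&=\eps^2\dv\langle B(Y)\rangle.\label{mean}
\end{align}
Here $\mathcal L(k_0,k)=(k_0-v\cdot\xi)^2I-Q(\xi)$, with $\xi=e_1+k$.

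Call an expression in given profiles \emph{admissible} if it is a finite sum, with coefficients bounded uniformly in $\eps$, of terms built from those profiles by products, by $\langle\cdot\rangle$, and by the maps $F\mapsto\partial_\theta^{-1}Z_jF^\circ$.

\begin{prop}\label{reduce}
There are polynomial matrices $P(k_0,k)$ and $P'(k)$, invertible at the origin, with the following property. Write
\[
a=P'(\mathcal K)(f,\eps^\delta g^\circ),\qquad \nabla\bar V=\eps^{1+\delta}M,
\]
where $f$ is a scalar profile of mean zero and $g$ has two components. Then $P(\mathcal K)$ applied to \eqref{osc} is the system
\begin{equation}\label{burgers}
\mathcal K_0f+\tfrac\eps2(f^2)^\circ=\eps^{1+\delta}\mathcal G_1,\qquad \eps^\delta g^\circ=\eps^{2\delta}\mathcal G_2 .
\end{equation}
Here $\mathcal G_1,\mathcal G_2$ have mean zero. They, and $\mathcal G_3:=\langle B(Y)\rangle$, are admissible in $f,g,M$.
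\end{prop}
\begin{proof}
Near $e_1$ there is an analytic orthogonal matrix $O(\xi)$ whose first column is the eigenvector for $\omega(\xi)^2$. Then $O^T\mathcal LO$ is block diagonal. Its lower $2\times2$ block is invertible at the origin, and its first entry is
\[
(k_0+H(\xi))\,(k_0-v\cdot\xi-\omega(\xi)).
\]
Put $\beta=\omega(e_1)/(3W_3(r\otimes e_1))$ and $P'=O\operatorname{diag}(\beta,1,1)$. There is an analytic invertible $P$ with $P\mathcal LP'=\operatorname{diag}(k_0+H,1,1)$. The first row of $P(0)$ is $-r^T/(2\beta\omega(e_1))$.

Replace $P$, $P'$ and $H$ by their Taylor polynomials of degree at least $1/\delta$. The identity then holds up to a polynomial which, evaluated at $\mathcal K$, is $\eps^2$ times an admissible operator. By Lemma \ref{flat}, $H(e_1+\mathcal K)$ is $\eps^{1+4\delta}$ times an admissible operator. Finally, $Y-\beta f\,r\otimes e_1$ is $\eps^\delta$ times an admissible expression, and the first component of $P(0)B(\beta fr\otimes e_1)e_1$ is $-f^2/2$. This gives \eqref{burgers}.
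\end{proof}

The first equation in \eqref{burgers} is equivalent to
\[
\partial_tf+f\partial_\theta f=\eps^\delta\partial_\theta\mathcal G_1 .
\]
To follow it up to the shock, we describe the graph of $f$ by a function $b(t,X,\alpha)$, periodic in $\alpha$:
\[
\theta=\Theta:=\alpha+tb,\qquad f=b,\qquad J:=\partial_\alpha\Theta=1+t\partial_\alpha b .
\]
Write $\tilde F$ for a profile $F$ expressed in the variable $\alpha$. Where $J>0$ we have $\partial_tf+f\partial_\theta f=\partial_tb/J$ and $\partial_\theta=J^{-1}\partial_\alpha$. So the equation becomes
\begin{equation}\label{b}
\partial_tb=\eps^\delta\partial_\alpha\tilde{\mathcal G}_1 .
\end{equation}
Also, $\langle f\rangle=0$ exactly when $\int b\,d\alpha=0$.

The point of these coordinates is that admissible expressions involve no division by $J$. Indeed, $\langle F\rangle=\frac1{2\pi}\int J\tilde F\,d\alpha$, and if $\langle F\rangle=0$, then
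\begin{equation}\label{nodiv}
\widetilde{\partial_\theta^{-1}Z_jF}=\Big(\partial_\alpha^{-1}\big(J\,Z_j\tilde F-Z_j\Theta\,\partial_\alpha\tilde F\big)\Big)^\circ ,
\end{equation}
where $\circ$ is taken with the weight $J$. We use these formulas to define $\tilde{\mathcal G}_i$ for every triple $z=(b,\tilde g,M)$, whatever the sign of $J$.

\section{Construction of Initial Data}\label{con}
We begin with the plane wave that the solution will follow near the shock. By the choice of $\beta$, the derivative of $\omega(G,e_1)$ at $G_0$ in the direction $\beta r\otimes e_1$ equals one. Hence the corresponding eigenvector field has an integral curve $\Gamma(c)$ with
\[
\Gamma(0)=0,\qquad\Gamma'(0)=\beta r,\qquad\omega(G_0+\Gamma(c)\otimes e_1,e_1)=v_1+c .
\]
Let $q(t,\theta)$ solve $\partial_tq+q\partial_\theta q=0$ with $q(0,\theta)=q_0(\theta)=-T^{-1}\sin\theta$. It is smooth for $t<T$, and the mean of any function of $q$ is independent of $t$. Put
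\[
\bar a=\langle\eps^{-1}\Gamma(\eps q)\rangle=O(\eps),\qquad a^\pl=\eps^{-1}\Gamma(\eps q)-\bar a,\qquad\bar V^\pl=\eps x_1\bar a .
\]
Then \eqref{ansatz} defines an exact simple wave $V^\pl(t,x_1)$ of \eqref{V}, with $\partial_1V^\pl=\Gamma(\eps q)$. Its profiles solve \eqref{osc} and \eqref{mean}.

The profiles $f^\pl$ and $g^\pl$ are smooth functions of $q$, with $f^\pl=q+O(\eps)$ and $g^\pl=O(\eps^{1-\delta})$. Also $M^\pl=O(\eps^{1-\delta})$. On the characteristic $\theta=y+tq_0(y)$ we have $\alpha=\theta-tf^\pl=y+O(\eps)$, with all derivatives. So $y\mapsto\alpha$ is a diffeomorphism for $0\le t\le T$. It follows that $z^\pl=(b^\pl,\tilde g^\pl,M^\pl)$ is smooth up to $t=T$, uniformly in $\eps$, and
\begin{equation}\label{plane}
b^\pl=q_0(\alpha)+O(\eps)\ \text{ with all derivatives},\qquad 1+T\partial_\alpha b^\pl(T)\ge0 .
\end{equation}

Let $\mathcal B$ be the set of families, indexed by $\eps$, of functions of $(t,X,\alpha)$ all of whose derivatives with respect to $Z_0,\dots,Z_3,\partial_\alpha$ are bounded in $L^\infty([0,T];L^2(dX\,d\alpha))$, uniformly in $\eps$. By Sobolev embedding, $\mathcal B$ is an algebra. By \eqref{nodiv}, admissible expressions map $\mathcal B$ to $\mathcal B$. Since they are polynomial, they change by an element of $\eps^\nu\mathcal B$ when $z$ does.

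Take $\chi\in C_c^\infty(\R^3;[0,1])$ equal to one on the unit ball. Given $z$, define $\mathcal Tz=(b^+,\tilde g^+,M^+)$ by
\begin{gather*}
b^+(t)=\chi(X)b^\pl(T)-\eps^\delta\int_t^T\partial_\alpha\tilde{\mathcal G}_1(z)\,dt',\qquad \tilde g^+=\eps^\delta\tilde{\mathcal G}_2(z),\qquad M^+=\eps^{-1-\delta}\nabla\bar V^+,\\
\mathcal P\bar V^+=\eps^2\dv\mathcal G_3(z),\qquad(\bar V^+,\partial_t\bar V^+)|_{t=T}=(\eps\chi(X)x_1\bar a,0).
\end{gather*}
The source in the last line lies in $\eps^2\ell_1^{-1}\mathcal B=\eps^{1+2\delta}\mathcal B$, and the gradient of the data lies in $\eps^2\mathcal B$. The operator $\mathcal P$ has constant coefficients. So the energy estimate gives $\partial\bar V^+\in\eps^{1+2\delta}\mathcal B$; the $Z_0$ derivatives are read off from the equation. The same argument applies to differences. Hence, for $z,z'\in\mathcal B$,
\[
z-z'\in\eps^\nu\mathcal B\quad\Longrightarrow\quad\mathcal Tz-\mathcal Tz'\in\eps^{\nu+\delta}\mathcal B .
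\]

Let $z_0=\chi(X)z^\pl$ and $z_n=\mathcal T^nz_0$. By \eqref{plane}, $z_1-z_0\in\eps^\delta\mathcal B$. Therefore
\begin{equation}\label{iter}
z_n-z_{n-1}\in\eps^{n\delta}\mathcal B,\qquad z_n-z_0\in\eps^\delta\mathcal B\qquad(n\ge1).
\end{equation}
Each $b_n$ has mean zero in $\alpha$. From the formula for $b^+$ and \eqref{plane}, for small $\eps$,
\begin{equation}\label{J}
J_n\ge1-\frac tT-C_n\eps^\delta(T-t)\ge\frac{T-t}{2T}.
\end{equation}
So for $t<T$ the triple $z_n$ defines smooth profiles. Together with the function $\bar V_n$ that produced $M_n$, they define a smooth function $V_n$ through \eqref{ansatz}. It is supported in $|x|\le c_*(T-t)+O(\ell_3)$.

\begin{prop}\label{approx}
There is a constant $C$, independent of $n$, such that the following hold for $\eps\le\eps_n$ and $0\le t\le T-\eps$.
\begin{enumerate}[(a)]
\item $|\nabla V_n|\le C\eps$, $\ |\partial\nabla V_n|\le C/(T-t)$, and $\|\partial V_n(t)\|_{H^4}\le\eps^{-C}$.
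\item $\|\partial V_n(0)\|_{H^k}\le C\eps^{1-k}(\ell_1\ell_2\ell_3)^{1/2}$ for $0\le k\le3$.
\item $\|\mathcal PV_n-\dv B(\nabla V_n)\|_{L^2}\le\eps^{n\delta-2}$.
\item $V_n=V^\pl$ in the cone $\mathcal C=\{|x|\le\ell_1-c_*(T-t)\}$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $\partial V_n=\eps F(t,X,x_1/\eps)$ with $\tilde F\in\mathcal B$. By the second part of \eqref{iter}, each seminorm of $\tilde F$ is bounded independently of $n$ once $\eps\le\eps_n$. In the variable $\alpha$, the operators $\partial_\theta$ and $Z_j$ become $J^{-1}\partial_\alpha$ and $Z_j-J^{-1}(Z_j\Theta)\partial_\alpha$. Thus one derivative in $(t,x)$ costs at most $C/(\eps J)$. This and \eqref{J} give (a). They also give (b), since $J=1$ at $t=0$ and $dx=\ell_1\ell_2\ell_3\,dX$.

By the first part of \eqref{iter}, $z_n$ solves \eqref{burgers} and \eqref{mean} with errors in $\eps^{n\delta}\mathcal B$. Let $R$ be the error in \eqref{osc}. Then $\tilde R\in\mathcal B$, and $P(\mathcal K)R$ is represented by an element of $\eps^{n\delta}\mathcal B$. Since $P(0)$ is invertible and $P(\mathcal K)-P(0)$ gains $\eps^{2\delta}$, a finite iteration gives $\tilde R\in\eps^{n\delta}\mathcal B$. The error in \eqref{V} is $\partial_\theta R$ plus the error in \eqref{mean}. Since $J\ge\eps/(2T)$, (c) follows.

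The values of $\mathcal Tz$ over $\mathcal C$ depend only on the values of $z$ over $\mathcal C$, by finite speed of propagation for $\mathcal P$. Over $\mathcal C$ we have $\chi=1$, and $z^\pl$ solves the equations exactly, with the final data used in $\mathcal T$. By induction, $z_n=z^\pl$ and $\bar V_n=\bar V^\pl$ there. This is (d).
\end{proof}

\section{Shock formation}\label{sho}
\begin{proof}[Proof of Theorem \ref{shock}]
We may assume $3\le s<\frac{25}8$. Choose $G_0$ so small that the data of $\bar U$ have norm at most $\eta/2$. Choose $T\le\eta$ small, and $\delta$ with $3\delta<\frac{25}8-s$. Put $t_0=T-\eps$.

Apply Lemma \ref{stab} to $V_n$ on $[0,t_0]$, with data at $t_0$, $\sigma=3$ and $k=4$. By Proposition \ref{approx}(a), $\|\partial\nabla V_n\|_{L^1L^\infty}\le C|\log\eps|$. Hence
\[
\rho\le\eps^{(n\delta-2)/4-C'},
\]
with $C'$ independent of $n$. Fix $n$ so large that $\rho\le\eps$. We obtain a smooth solution $V$ on $[0,t_0]$ with the same data as $V_n$ at $t_0$. It is supported in $|x|\le c_*T+o(1)$. Since $\ell_1\ell_2\ell_3=\eps^{9/4-6\delta}$, part (b) and Poincar\'e's inequality give
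\[
\|(V,\partial_tV)(0)\|_{\mathcal H^s}\lesssim\eps+\eps^{25/8-s-3\delta}\to0 .
\]
By \eqref{glue}, $U=\bar U+V$ solves \eqref{main} on $[0,t_0]$. Its data are smooth and compactly supported, and have norm at most $\eta$ when $\eps$ is small.

We have $\eps\ll\ell_1$. So by part (d), the data of $V$ at $t_0$ are those of $V^\pl$ on $|x|\le\ell_1/2$. Let
\[
\Omega_t=\{|x|\le\ell_1/2-c_*(t-t_0)\},\qquad t_0\le t\le T .
\]
By uniqueness, every smooth continuation of $U$ equals $G_0x+V^\pl$ in this cone. Each $\Omega_t$ contains the ball of radius $\ell_1/4$, and hence a full period in $x_1$. Moreover $|\partial_1^2V^\pl|\gtrsim|\partial_\theta q|$, and
\[
\int_0^{2\pi}|\partial_\theta q|^2\,d\theta=\frac1{T^2}\int_0^{2\pi}\frac{\cos^2y}{1-(t/T)\cos y}\,dy\to\infty\qquad\text{as }t\to T .
\]
Thus the $H^2(\Omega_t)$ norm blows up as $t\to T$, and $t_0<T^*\le T$.
\end{proof}

\section{Estimate for $\partial\nabla U$}\label{str}
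Let $A_0=D^2W_2$, and let $P_\lambda$ be a smooth projection to spatial frequencies $|\xi|\sim\lambda$. We consider
\begin{equation}\label{lin}
\partial_t^2u=\partial_a(A^{ab}(t,x)\partial_bu),\qquad(A^{ab})^T=A^{ba},\qquad|A-A_0|\le\kappa_1 .
\end{equation}
Here the $A^{ab}$ are real $3\times3$ matrices, and $\kappa_1$ is small in terms of $c_1$ and $c_2$.

\begin{prop}\label{strich}
Let $\lambda\ge1$, and let $I$ be an interval with $|I|\le1$ and $\lambda|I|^2\|\partial A\|_{L^2(I;L^\infty)}^2\le1$. Then for every $\delta>0$, solutions of \eqref{lin} satisfy
\[
\|P_\lambda u\|_{L^2(I;L^\infty)}\le C_\delta\lambda^{1/4+\delta}|I|^{1/4}\|\partial u\|_{L^\infty(I;L^2)} .
\]
\end{prop}

We first prove the counting lemma on which this rests. Fix a constant tensor $A_*$ with $|A_*-A_0|\le\kappa_1$, and put $Q_*(\xi)=A_*^{ab}\xi_a\xi_b$. The largest eigenvalue of $Q_*$ is separated from the other two.

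For $\xi=\xi_1(1,\theta)$ with $\xi_1>0$ and $|\theta|\le3$, project $e_2,e_3$ onto the sum of the two lower eigenspaces and orthonormalize. This gives a smooth $3\times2$ matrix $\mathsf E(\xi)$. Write
\[
\mathsf M(\xi):=\mathsf E^T\sqrt{Q_*}\,\mathsf E=\omega_0I+p_1\Sigma_1+p_2\Sigma_2,\qquad\Sigma_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\Sigma_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The eigenvalues of $\mathsf M$ are $\omega_0\pm|p|$. As functions of $\theta$ at $\xi_1=1$, both $\omega_0-c_2\sqrt{1+|\theta|^2}$ and $p$ are $O(\kappa_1)$ in $C^2$.

For the largest eigenvalue we use the same notation, with $\mathsf E$ a single column, $p=0$, and $c_1$ in place of $c_2$.

Let $\hat p=p/|p|$, or any unit vector if $p=0$. For a small parameter $\tilde h$, put
\[
\phi=\tilde h/\max(|p(1,\theta)|,\tilde h).
\]

\begin{lem}\label{count}
Let $\varrho\ge\tilde h$ and $z\in\R^2$. Consider the set of $|\theta|\le1$ for which
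\[
|\nabla_\theta\omega_0+(\nabla_\theta p)^T\nu-z|\le\varrho
\]
for some $\nu=(\pm1+a_1\phi^2)\hat p+a_2\phi\,\hat p^\perp$ with $|a_1|,|a_2|\le\varrho/\tilde h$. Its area is at most $C\varrho|\log\tilde h|^2$, uniformly in $A_*$ and $z$.
\end{lem}
\begin{proof}
We may assume that $\varrho$ is small. The functions $\omega_0$ and $p$ are semialgebraic in $(A_*,\theta)$, so all sets and maps below belong to fixed semialgebraic families. In such a family the number of connected components is uniformly bounded \cite{BCR}. In particular, each set meets every line in boundedly many intervals, and each map has boundedly many regular preimages of any point.

Restrict to $\gamma\le\max(|p|,\tilde h)<2\gamma$, with $\gamma$ dyadic, and put $k=\varrho/\gamma$. Then $|a_2\phi|\le k$ and $|a_1\phi^2|\le\min(k,k^2)$.

\emph{Case $k\le1$.} Here $\nu$ lies in the annulus $\mathcal A=\{\,||\nu|-1|\le2k^2\}$, whose area is $O(k^2)$. For $|\nu|\le4$, the Hessian $\mathsf H$ of $\omega_0+\nu\cdot p$ is uniformly positive. Hence $\theta$ is within $C\varrho$ of the unique solution $\theta(\nu)$ of
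\[
\nabla\omega_0+(\nabla p)^T\nu=z,
\]
and $|p(\theta(\nu))|\le C\gamma$. Let $\mathcal A'$ be the set of $\nu\in\mathcal A$ for which $\theta(\nu)$ exists in $|\theta|<2$ and obeys this bound. We have
\[
D\theta=-\mathsf H^{-1}(\nabla p)^T,\qquad D(p\circ\theta)=-\nabla p\,\mathsf H^{-1}(\nabla p)^T .
\]
So $|\det D\theta|^2\sim|\det D(p\circ\theta)|$. By the Cauchy--Schwarz inequality and the area formula,
\[
|\theta(\mathcal A')|\le\int_{\mathcal A'}|\det D\theta|\lesssim|\mathcal A|^{1/2}\Big(\int_{\mathcal A'}|\det D(p\circ\theta)|\Big)^{1/2}\lesssim k\gamma=\varrho .
\]
Now thicken $\theta(\mathcal A')$ by $C\varrho$, first horizontally and then vertically. Each step adds area $O(\varrho)$, by the bound on the number of intervals.

\emph{Case $k>1$.} Here $|\nu|\le3k$, so $|\nabla\omega_0-z|\lesssim k|\nabla p|+\varrho$. The points with $|\nabla p|\le\gamma$ lie in a disc of radius $C\varrho$. The points with $|\nabla p|\sim g\ge\gamma$, for $g$ dyadic, lie in a disc of radius $Ckg$. At each of them $|p|\le2\gamma$, and $|\partial_ip_j|\gtrsim g$ for some $i,j$. For fixed $i,j$, these two conditions define a set that meets every line in direction $i$ in length $O(\gamma/g)$. So the area is $O(kg\cdot\gamma/g)=O(\varrho)$.

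Summing over $\gamma$ and $g$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strich}]
Rescale $I$ to $[0,1]$. The frequency becomes $\Lambda=\lambda|I|$, and the hypothesis becomes $\|\partial A\|_{L^2L^\infty}\le h:=\Lambda^{-1/2}$. If $\Lambda\lesssim1$, Bernstein's inequality suffices, so assume that $h$ is small. Extend $A$ to $-1\le t\le2$ by reflection, and continue $u$ as a solution.

Normalize $\|\partial u\|_{L^\infty L^2}=\Lambda$, and replace $u$ by $P_\Lambda u$. The commutator estimate gives
\[
\|u\|_{L^\infty L^2}\lesssim1,\qquad\|\partial_t^2u-A^{ab}\partial_a\partial_bu\|_{L^2L^2}\lesssim h\Lambda .
\]
We must prove $\|u\|_{L^2([0,1];L^\infty)}\lesssim\Lambda^{5/4+\delta}$.

\medskip\noindent\textbf{Step 1: Passage to phase space.}
Write $X=(t,x)$ and $\zeta=(\tau,\xi)$. Take $\varphi=\varphi_0(t)\varphi_1(x)$ with $\varphi(0)=1$, $\varphi_0\in C_c^\infty(-1,1)$ and $\hat\varphi_1\in C_c^\infty$. Set
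\[
w_\beta(X,\zeta)=h^{-2}\int u(X+Y)(\partial^\beta\varphi)(Y/h)e^{-i\zeta\cdot Y}dY,\qquad g_\beta=(\partial_t^2-A^{ab}(X)\partial_a\partial_b)w_\beta .
\]
These vanish unless $|\xi|\sim\Lambda$. The operators $D_j=\partial_j-i\zeta_j$ satisfy $D_jw_\beta=-h^{-1}w_{\beta+e_j}$. Fourier inversion, and Sobolev embedding at scale $h$, give
\begin{equation}\label{inv}
|u(X)|\lesssim h^2\int|w_0|\,d\zeta,\qquad|w_0(t,x,\zeta)|^2\lesssim h^{-3}\sum_{|\beta|\le2}\int_{|x'-x|\le h}|w_\beta(t,x',\zeta)|^2dx' .
\end{equation}

Fix an integer $n\ge5+1/\delta$, and put
\[
R^2=\sum_{|\beta|\le n}\big(|w_\beta|^2+\Lambda^{-2}|g_\beta|^2\big).
\]
When the time component of $Y$ is at most $h$, we have $|A(X+Y)-A(X)|\le h\,\mathsf m(t)(1+|Y|/h)$, where $\|\mathsf m\|_{L^2}\lesssim h$. Also $\|\nabla^2u\|_{L^\infty L^2}\lesssim\Lambda^2$. So Plancherel's theorem gives $\|g_\beta\|_{L^2}\lesssim h^2\Lambda^2+h\Lambda\lesssim\Lambda$, and hence
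\[
\|R\|_{L^2([0,1]\times\R^3\times\R^4)}\lesssim1 .
\]

Let $\mathsf B\subset\R^3$ be a unit cube, and let $\mathsf B^*$ be a fixed large dilate of it. It suffices to prove
\begin{equation}\label{local}
\|u\|_{L^2([0,1];L^\infty(\mathsf B))}\lesssim\Lambda^{5/4+\delta}\|R\|_{L^2([0,1]\times\mathsf B^*\times\R^4)},
\end{equation}
since we can then sum the squares over $\mathsf B$. On $[0,1]\times\mathsf B^*$ we have $|A-A_*|\lesssim h$ for some constant tensor $A_*$.

Let $L(X,\zeta)=A^{ab}(X)\xi_a\xi_b-\tau^2$ and $L_*(\zeta)=Q_*(\xi)-\tau^2$. Expanding $g_\beta=L(X,\zeta-iD)w_\beta$ gives, for $|\beta|\le n-2$,
\begin{equation}\label{first}
L(X,\zeta)w_\beta-i\,\partial_\zeta L_*(\zeta)\cdot Dw_\beta=O(\Lambda R).
\end{equation}
In particular,
\begin{equation}\label{alg}
|L_*w_\beta|\lesssim h\Lambda(\Lambda+|\tau|)\sum_{|\beta'|\le|\beta|+1}|w_{\beta'}|+\Lambda R .
\end{equation}

\medskip\noindent\textbf{Step 2: Away from the characteristic set.}
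Put $\tilde h=h^{1-\delta}$. Suppose that $|\tau|$ is at distance at least $\tilde h\Lambda$ from the spectrum of $\sqrt{Q_*(\xi)}$. Then \eqref{alg} gives
\[
|w_\beta|\lesssim\frac{\Lambda}{\Lambda+|\tau|}\Big(h^\delta\sum_{|\beta'|\le|\beta|+1}|w_{\beta'}|+hR\Big).
\]
Iterating, we get $|w_\beta|\lesssim hR\Lambda/(\Lambda+|\tau|)$ for $|\beta|\le2$. By \eqref{inv} and the Cauchy--Schwarz inequality in $\zeta$, this region contributes to \eqref{local} with the factor $h^2\cdot h^{-3/2}\cdot h\cdot\Lambda^2=\Lambda^{5/4}$.

\medskip\noindent\textbf{Step 3: The energy flux.}
It remains to treat $||\tau|-\omega_0\mp|p||\le\tilde h\Lambda$, for one choice of $\mathsf E$ and of the sign. By conjugation and a finite decomposition into cones, we may assume $\tau<0$ and $\xi=\xi_1(1,\theta)$, with $\xi_1>0$ and $|\theta|\le1$.

Fix $\zeta$, and let $w=w_\beta$ with $|\beta|\le2$. Pair \eqref{first} with $w$ and take imaginary parts. Since $L(X,\zeta)$ is real and symmetric,
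\begin{equation}\label{flux}
\partial_t|w|^2+\dv\mathsf J=O(R^2),\qquad\mathsf J=\frac{\langle\nabla_\xi Q_*\,w,w\rangle}{2|\tau|}.
\end{equation}
By \eqref{alg}, $|(\sqrt{Q_*}-|\tau|)w|\lesssim h\Lambda R$. So $\mathsf y=\mathsf E^Tw$ satisfies $w=\mathsf E\mathsf y+O(hR)$ and $|(\mathsf M-|\tau|)\mathsf y|\lesssim h\Lambda R$. Differentiate the identity $\mathsf M^2=\mathsf E^TQ_*\mathsf E$, and use $Q_*\mathsf E=\mathsf E\mathsf M^2$ and $\mathsf E^T\mathsf E=I$. This gives
\[
\mathsf J=\langle\nabla\mathsf M\,\mathsf y,\mathsf y\rangle+O(hR^2)=\nabla\omega_0|\mathsf y|^2+(\nabla p)^T\mathsf s+O(hR^2),\qquad\mathsf s_j=\langle\Sigma_j\mathsf y,\mathsf y\rangle .
\]
The component of $\mathsf y$ along the eigenvector for $\omega_0\mp|p|$ is $O(\phi R)$. Therefore $\mathsf s\cdot\hat p=\pm|\mathsf y|^2+O(\phi^2R^2)$ and $\mathsf s\cdot\hat p^\perp=O(\phi R^2)$.

Define a velocity and a symmetric convex body in $\R^3$ by
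\begin{gather*}
\mathcal V=\nabla\omega_0\pm(\nabla p)^T\hat p,\\
\mathcal O=\big\{x+(\nabla p)^T(a_1\phi^2\hat p+a_2\phi\,\hat p^\perp):\ |x|\le\tilde h,\ |a_1|,|a_2|\le1\big\}.
\end{gather*}
In the norm whose unit ball is $\mathcal O$, we have shown that
\[
\|\mathsf J-\mathcal V|w|^2\|_{\mathcal O}\lesssim R^2 .
\]

Let $\mathsf T_y=\{(t,x):\|x-y-t\mathcal V\|_{\mathcal O}\le1\}$, and consider only the tubes that meet $[0,1]\times\mathsf B$. Test \eqref{flux} against $(3-\|x-y-t\mathcal V\|_{\mathcal O})_+$. We obtain
\[
\sup_{0\le t\le1}\int_{\|x-y-t\mathcal V\|_{\mathcal O}\le2}|w|^2dx\lesssim\int_0^1\!\!\int_{\|x-y-t\mathcal V\|_{\mathcal O}\le3}R^2\,dx\,dt=:m(y,\zeta)^2 .
\]
Since $\mathcal O$ contains the ball of radius $h$, \eqref{inv} gives
\[
|w_0(t,x,\zeta)|\lesssim h^{-3/2}\int m(y,\zeta)1_{\mathsf T_y}(t,x)\frac{dy}{|\mathcal O|}\qquad(x\in\mathsf B).
\]
Moreover, the norm of $m$ in $L^2(dy\,d\zeta/|\mathcal O|)$ is bounded by the norm of $R$ in \eqref{local}.

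\medskip\noindent\textbf{Step 4: Counting tubes.}
Fix a measurable curve $x(t)\in\mathsf B$, and let
\[
(\mathcal Sm)(t)=\iint m\,1_{\mathsf T_y}(t,x(t))\,\frac{dy\,d\zeta}{|\mathcal O|}.
\]
The kernel of $\mathcal S\mathcal S^*$ is at most the measure of the set of $\zeta$ for which $x(t)-x(t')\in(t-t')\mathcal V+2\mathcal O$. Divide this relation by $t-t'$ and take its last two components. Lemma \ref{count} then applies, with $\varrho=2\tilde h/|t-t'|$. The variable $\tau$ ranges over length $O(\tilde h\Lambda)$, and $d\xi=\xi_1^2\,d\xi_1\,d\theta$. So the kernel is at most
\[
C\tilde h\Lambda^4\min\big(1,\ \tilde h|\log h|^2/|t-t'|\big).
\]
Schur's test gives $\|\mathcal S\|^2\lesssim\tilde h^2\Lambda^4|\log h|^3$. By \eqref{inv}, this region contributes to \eqref{local} with the factor
\[
h^{1/2}\tilde h\Lambda^2|\log h|^{3/2}\lesssim\Lambda^{5/4+\delta}.
\]
The curve was arbitrary, so \eqref{local} is proved.
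\end{proof}

\begin{proof}[Proof of Theorem \ref{lwp}]
First let the data belong to every $\mathcal H^k$ and have small norm $\eta$ in $\mathcal H^s$. Assume that $\|\partial\nabla U\|_{L^2L^\infty}\le\eta^{1/2}$ on an interval $[0,T]\subset[0,1]$. By \eqref{tame}, $\|\partial U\|_{L^\infty H^{s-1}}\lesssim\eta$, so $\nabla U$ remains small.

Each component $u$ of $\partial U$ solves \eqref{lin} with $A=D^2W(\nabla U)$, and $\|\partial u\|_{L^\infty H^{s-2}}\lesssim\eta$. The function $u_\lambda=P_\lambda u$ solves the same equation with the source $F_\lambda=\partial_a[P_\lambda,A^{ab}]\partial_bu$. Splitting $A$ at frequency $\lambda$ gives the usual bound
\[
\lambda^{s-2}\|F_\lambda\|_{L^2}\lesssim\|\nabla A\|_{L^\infty}\|\nabla u\|_{H^{s-2}}+\|\nabla A\|_{H^{s-2}}\|\nabla u\|_{L^\infty}.
\]
Hence $\|\partial u_\lambda\|_{L^\infty L^2}+\|F_\lambda\|_{L^1L^2}\lesssim\eta\lambda^{2-s}$.

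Divide $[0,T]$ into $O(\lambda^{1/3})$ intervals $I$ on which $|I|\le\lambda^{-1/3}$ and $\|\partial A\|^2_{L^2(I;L^\infty)}\le\lambda^{-1/3}$. On each of them, Proposition \ref{strich} and Duhamel's formula apply. Summing the squares, we get
\[
\|\nabla u_\lambda\|_{L^2L^\infty}\lesssim\lambda\cdot\lambda^{1/6}\cdot\lambda^{1/4+\delta-1/12}\cdot\eta\lambda^{2-s}=\eta\lambda^{10/3+\delta-s}.
\]
This is summable over dyadic $\lambda\ge1$ if $\delta<s-\frac{10}3$. Low frequencies are handled by Bernstein's inequality. Thus $\|\partial\nabla U\|_{L^2L^\infty}\lesssim\eta$, which improves the assumption. So the solution is smooth on $[0,1]$ and obeys \eqref{apriori}.

For general data, let $U^j$ be the solution whose data are truncated to frequencies at most $2^j$. By \eqref{apriori}, the estimates \eqref{tame} and \eqref{diff} hold uniformly in $j$. They give
\[
\|\partial(U^{j+1}-U^j)\|_{L^\infty L^2}\lesssim2^{-(s-1)j}\mathsf c_j,\qquad\|\partial U^j\|_{L^\infty H^s}\lesssim2^j\mathsf c_j,
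\]
where $(\mathsf c_j)\in\ell^2$ is a frequency envelope for the data. As in \cite{IT}, it follows that $U^j$ converges in $C([0,1];\mathcal H^s)$, uniformly on compact sets of data. This gives existence and continuous dependence. Uniqueness follows from \eqref{diff}.
\end{proof}

\section{Ill-posedness mechanism up to $H^{13/4}$}\label{ill}
We now prove Theorem \ref{inflation}. Take $G_0$ and $v$ from Lemma \ref{circle}, with $G_0$ so small that the data of $\bar U$ have norm at most $\eta/3$. We use the frame moving with velocity $ve_1$, and put $H(\xi)=\omega(\xi)-v\xi_1$.

The remaining parameters are chosen in this order: $T\le\eta$ small, then $K$ large, then $\mu$ large, then $\Lambda$ large.

\medskip\noindent\textbf{Step 1: A focused wave.}
Let $\psi(k_1,k_3)=(\kappa k_1k_3-k_3^2)^{1/2}$, on a small disc $\mathsf D$ centered at $(1,\kappa/2)$. Let $\Xi$ be the set of points
\[
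\xi=\mu(k_1,\psi(k),k_3)+\mu^{1/2}l\,e_2,\qquad k\in\mathsf D,\quad|l|\le1 .
\]
Then $|\Xi|\sim\mu^{5/2}$. By Lemma \ref{circle}(a), $H$ vanishes to second order on the cone. So $H=O(1)$ and $\nabla H=O(\mu^{-1/2})$ on $\Xi$.

Let $r(\xi)$ be a smooth unit eigenvector for $\omega(\xi)^2$. Take $f\in C_c^\infty(\mathsf D)$, and $\chi_1\in C_c^\infty(-1,1)$ with integral one. Let $V_1$ be the sum of
\[
\frac K{\mu^2}\operatorname{Re}\iint e^{i(x\cdot\xi-tH(\xi))}r(\xi)f(k)\chi_1(l)\,dl\,dk
\]
and its mirror image. Then $\mathcal PV_1=0$ and $\dv V_1=0$.

Write $\mathcal E$ for any quantity that is $O(T)+o(1)$ as $\mu\to\infty$, where the $O(T)$ is independent of $K$. For $|t|\le T$ and $y=(y_1,y_3)$ in the unit disc, we have in $C^1_y$
\begin{equation}\label{Phi}
\frac{\sigma_2}v\,\partial_2V_1^2\Big(t,\frac{y_1}\mu,0,\frac{y_3}\mu\Big)=\frac K\mu\big(\Phi(y)+\mathcal E\big),\qquad\Phi=\frac{2\sigma_2}v\operatorname{Re}\int e^{ik\cdot y}\,i\,r_2\,\psi f\,dk .
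\end{equation}
Here $V_1^2$ is the second component of $V_1$, and $r_2$ is evaluated on the cone. Since $r_2\psi\neq0$ on $\mathsf D$, we can prescribe the moments of $r_2\psi f$ of order at most two. We fix $f$ so that
\[
\Phi(y)=-y_1-\tfrac12y_3^2+O(|y|^3).
\]

For $j=0,1$, the definition of $V_1$ and Plancherel's theorem give
\begin{equation}\label{V1}
\|\partial\partial_t^jV_1\|_{L^\infty}\lesssim\mu^{-1},\qquad\|\partial\partial_t^jV_1\|_{L^\infty L^2}\lesssim\mu^{-9/4}.
\end{equation}
We also need a gain in $L^4$. If $\xi'\in\Xi\cap(\xi-\Xi)$, then
\[
\psi(\xi_1',\xi_3')+\psi(\xi_1-\xi_1',\xi_3-\xi_3')=\xi_2+O(\mu^{1/2}).
\]
The second derivative of the left side in $\xi_3'$ is at most $-c/\mu$. So for fixed $\xi_1'$, the variable $\xi_3'$ lies in a set of measure $O(\mu^{3/4})$. Thus $|\Xi\cap(\xi-\Xi)|\lesssim\mu^{9/4}$. By Plancherel's theorem and the Cauchy--Schwarz inequality, functions with spectrum in $\Xi$ obey $\|u\|_{L^4}^2\lesssim\mu^{9/8}\|u\|_{L^2}^2$. Hence
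\begin{equation}\label{L4}
\|\nabla\partial_t^jV_1\|_{L^\infty L^4}\lesssim\mu^{9/16-9/4}.
\end{equation}

\medskip\noindent\textbf{Step 2: An exact solution close to $V_1$.}
Let $\chi_2(t)$ be smooth, equal to one for $t\ge0$, and zero near $t=-T$. Let $\mathcal P^{-1}$ denote the solution operator with zero data at $-T$. On $[-T,T]$, define
\[
V_{n+1}=V_1+\mathcal P^{-1}\big(\chi_2\dv B(\nabla V_n)\big).
\]
Each $V_n$ is mirror symmetric and has frequencies at most $C_n\mu$. Put $\delta=\frac1{64}$ and
\[
\|V\|_*=\sum_{j=0}^1\Big(\|\partial\partial_t^jV\|_{L^\infty L^2}+\mu^{-5/4-\delta}\|\nabla\partial_t^jV\|_{L^2L^\infty}\Big).
\]
Proposition \ref{strich} with constant coefficients gives $\|\mathcal P^{-1}F\|_*\lesssim\|(F,\partial_tF)\|_{L^1L^2}$, for $F$ with such frequencies that vanishes near $-T$. By interpolation, $\|\nabla\partial_t^jV\|_{L^4L^4}\lesssim\mu^{5/8+\delta}\|V\|_*$. Write $B(\cdot,\cdot)$ for the bilinear form of $B$. Using \eqref{L4} for the first estimate, we obtain
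\begin{align*}
\|\mathcal P^{-1}\chi_2\dv B(\nabla V_1,\nabla V)\|_*&\lesssim\mu^{-1/16+\delta}\|V\|_*,\\
\|\mathcal P^{-1}\chi_2\dv B(\nabla V',\nabla V)\|_*&\lesssim\mu^{9/4+\delta}\|V'\|_*\|V\|_* .
\end{align*}
Since $\|V_1\|_*\lesssim\mu^{-9/4}$ by \eqref{V1}, induction gives
\[
\|V_{n+1}-V_n\|_*\le C_n\mu^{-9/4-3/64-(n-1)/32}.
\]
So on $[0,T]$ the error of $V_n$ in \eqref{V} is $O(\mu^{-n/32})$ in $L^1L^2$. Also, by Sobolev embedding in time, $\|\nabla(V_n-V_1)\|_{L^\infty}\lesssim\mu^{-1-1/32}$. In particular $\partial\nabla V_n$ is bounded, independently of $n$ once $\mu$ is large.

Integration by parts in $\xi$ shows that $V_1=O(\mu^{-\infty})$ in every Sobolev norm on $|x|\ge T$. By finite speed of propagation and induction, the same holds for $V_n$ on $|x|\ge T+c_*(t+T)$. As $T$ is small, we may therefore cut $V_n$ off symmetrically to $|x|\le\frac18$, at a cost $O(\mu^{-\infty})$.

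Now apply Lemma \ref{stab} with $\sigma=3$, $k=4$ and $n$ large. It gives a smooth, mirror symmetric solution $V^\flat$ on $[0,T]$, of small support, such that
\begin{equation}\label{flatV}
\begin{gathered}
\|(V^\flat,\partial_tV^\flat)\|_{L^\infty\mathcal H^s}\lesssim\mu^{s-13/4},\\
\mu\|\nabla(V^\flat-V_1)\|_{L^\infty}+\|\nabla^2(V^\flat-V_1)\|_{L^\infty}\lesssim\mu^{-1/32}.
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 3: A ray along which the frequency grows.}
Consider the rays of the Hamiltonian $\omega(G_0+\nabla V^\flat,\xi)-v\xi_1$ with direction near $e_1$. By mirror symmetry, the set $x_2=\xi_2=0$ is invariant. On it, write the Hamiltonian as $\xi_1\mathsf h(t,x_1,x_3,\theta)$, where $\theta=\xi_3/\xi_1$. Hamilton's equations are
\[
\dot x_1=\mathsf h-\theta\mathsf h_\theta,\qquad\dot x_3=\mathsf h_\theta,\qquad\dot\theta=-\mathsf h_{x_3}+\theta\mathsf h_{x_1},\qquad\dot\xi_1=-\xi_1\mathsf h_{x_1}.
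\]
By Lemma \ref{circle}(c),(d) and \eqref{flatV},
\[
\mathsf h=v\big(\sqrt{1+\theta^2}-1\big)+\frac{\sigma_2}v\partial_2V_1^2+\mathsf h',
\]
where $\mu|\mathsf h'|+|\nabla_x\mathsf h'|\lesssim\mu^{-1/32}+|\theta|$ and $|\mathsf h'_\theta|\lesssim\mu^{-1}$.

Put $y=\mu(x_1,x_3)$ and $\theta=(K/v\mu)^{1/2}\vartheta$. Let $\rho$ be small, and consider the box
\[
|y_1|\le\rho,\qquad|y_3+\vartheta|\le\rho,\qquad|y_3-\vartheta|\le\rho .
\]
In this box, \eqref{Phi} gives
\begin{align*}
\dot y_1&=K\big(-y_1+O(\rho^2)+\mathcal E\big),\\
\tfrac d{dt}(y_3\pm\vartheta)&=\pm(Kv\mu)^{1/2}\big(y_3\pm\vartheta+O(\rho^2)+\mathcal E\big),\\
\tfrac d{dt}\log\xi_1&=K\big(1+O(\rho^2)+\mathcal E\big).
\end{align*}
The constants in $O(\rho^2)$ depend only on $\Phi$. Fix $\rho$ small, and require $T\le\rho^2$. For large $\mu$, rays can leave the box only through the two faces $y_3+\vartheta=\pm\rho$, and they cross these faces transversally.

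Start rays from the segment $y_1=y_3-\vartheta=0$. The starting points that leave through the one face before time $T$, and those that leave through the other, form two disjoint, nonempty, relatively open sets. Since the segment is connected, some ray stays in the box on $[0,T]$. Along it,
\begin{equation}\label{growth}
|\xi(T)|\ge\tfrac12e^{KT/2}|\xi(0)|.
\end{equation}

\medskip\noindent\textbf{Step 4: Norm inflation.}
Fix $\mu$ so large that the first norm in \eqref{flatV} is at most $\eta/4$, and return to the original frame. We use the Gaussian beam construction \cite{Ralston} for a simple characteristic. For equation \eqref{lin} with $A=D^2W(G_0+\nabla V^\flat)$, it provides
\[
z=\Lambda^{3/4}(\mathsf a_0+\Lambda^{-1}\mathsf a_1)e^{i\Lambda\Psi},
\]
supported near the ray $x(t)$, which solves the equation with an error $O(\Lambda^{1/2})$ in $L^\infty L^2$. The smooth functions $\mathsf a_0,\mathsf a_1,\Psi$ do not depend on $\Lambda$, and $\operatorname{Im}\Psi\gtrsim|x-x(t)|^2$. On the ray, $\Psi$ is real, $\mathsf a_0\ne0$, and $\partial\Psi=(-\omega,\xi(t))$.

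The quantity $\operatorname{Im}\int\partial_tz\cdot\bar z\,dx$ is conserved up to $O(\Lambda^{1/2})$. So $\omega\|z(t)\|_{L^2}^2$ is constant along the ray, up to $o(1)$. Consequently, by \eqref{growth}, for large $\Lambda$,
\[
\|\operatorname{Re}z(T)\|_{H^s}\ge c\,e^{(s-1/2)KT/2}\,\|\operatorname{Re}(z,\partial_tz)(0)\|_{\mathcal H^s},
\]
with $c>0$ independent of $K$ and $\mu$.

Set $\tilde V=V^\flat+c_\Lambda\Lambda^{-s}\operatorname{Re}z$. The factor $c_\Lambda$, which is bounded as $\Lambda\to\infty$, is chosen so that the second term has data of norm $\eta/3$. The second derivatives of this term are $O(\Lambda^{11/4-s})$, and so tend to zero. Since $s<\frac{13}4$, the error of $\tilde V$ in $L^1L^2$ is
\[
O(\Lambda^{1/2-s}+\Lambda^{15/4-2s})=O(\Lambda^{15/4-2s}).
\]
Also $\|\partial\tilde V\|_{L^\infty H^k}=O(\Lambda^{k+1-s})$ for $k\ge4$. The quantity $\rho$ in Lemma \ref{stab} is therefore $O(\Lambda^\nu)$, where
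\[
\nu=\Big(\frac{15}4-2s\Big)\Big(1-\frac\sigma k\Big)+\frac{(k+1-s)\sigma}k\ \longrightarrow\ \frac{25}4-2s\qquad\Big(k\to\infty,\ \sigma\downarrow\frac52\Big).
\]
Since $s>\frac{25}8$, we can choose $k$ and $\sigma$ with $\nu<0$. The solution $V$ with the data of $\tilde V$ at $t=0$ is then smooth on $[0,T]$, and $\|V-\tilde V\|_{L^\infty H^s}\to0$ as $\Lambda\to\infty$.

By \eqref{glue}, $U=\bar U+V$ solves \eqref{main}, with compactly supported smooth data of norm at most $\eta$. Moreover,
\[
\|U(T)\|_{H^s}\ge\tfrac13c\,\eta\,e^{(s-1/2)KT/2}-C\eta ,
\]
with $C$ independent of $K$. This exceeds $1/\eta$ if $K$ was chosen large enough. Theorem \ref{inflation} is proved.\hfill$\Box$

\end{document}
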